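\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\co}{\colon\thinspace}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\str}{str}

\begin{document}

\title[The Whitehead double conjecture]{A counterexample to the\\ Whitehead double conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Whitehead double of a link $L$ has been conjectured to be freely slice exactly when $L$ is homotopically trivial. We show that this fails for a homotopically trivial link with three components. More generally, if $L$ is homotopically trivial and its double is freely slice, then $L$ stays homotopically trivial when a parallel copy of \emph{some} component is added. The sufficient condition of Freedman and Teichner asks this of \emph{every} component. Thus Milnor's invariants with a repeated index obstruct $4$-dimensional topological surgery.
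\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Since the 1980s Milnor's link homotopy has been expected to mark the limit of topological surgery in dimension four. The expectation has a precise form in terms of Whitehead doubles. We show that surgery already fails on the homotopically trivial side of this line.

As in \cite{FK}, a link is \emph{freely slice} if it bounds disjoint locally flat disks in $D^4$ and the fundamental group of their complement is freely generated by meridians. Let $Wh(L)$ be the untwisted Whitehead double of $L=(l_1,\ldots,l_n)$, with any choice of clasps. The \emph{Whitehead double conjecture} states that $Wh(L)$ is freely slice if and only if $L$ is homotopically trivial. It is implicit in \cite{Fr88, FL, FT} and is formulated in \cite[Conjecture 1.1]{CFT} and \cite{CP}. Freedman proved it for $n\le 2$ \cite{Fr88}.

Let $l_i'$ denote an untwisted parallel copy of $l_i$. The link $L$ is \emph{(homotopically trivial)$^+$} if $L\cup l_i'$ is homotopically trivial for every $i$. Freedman and Teichner proved that $Wh(L)$ is then freely slice \cite{FT}, and their theorem was extended to other good boundary links in \cite{CKP}. The conjecture predicts that the $+$ can be removed. Freedman and Krushkal \cite{FK}, after finding a homotopy solution to the A-B slice problem, suggested that the $+$ might be a real distinction, and that $\bar\mu$-invariants with repeated indices might take part in a surgery obstruction. Both suggestions are correct.

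\begin{thm}\label{three}
Let $L$ be a homotopically trivial $3$-component link such that $\bar\mu_{1123}$, $\bar\mu_{2231}$ and $\bar\mu_{3312}$ are all non-zero. Then $Wh(L)$ is not freely slice. Such links exist, so the Whitehead double conjecture is false.
\end{thm}

By Freedman's theorem, three components is the least possible. Theorem \ref{three} is a case of a general necessary condition, a triangular version of the $+$ hypothesis.

\begin{thm}\label{general}
Suppose $L$ is homotopically trivial and $Wh(L)$ is freely slice. Then the components of $L$ may be ordered so that $l_1\cup\ldots\cup l_i\cup l_i'$ is homotopically trivial for every $i$.
\end{thm}

A surgery problem can be solved if its kernel is represented by a $\pi_1$-null collection of spheres \cite[Chapter 6]{FQ}, or if its fundamental group is good, for example cyclic. These two hypotheses cannot be combined.

\begin{thm}\label{surgery}
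There is an unobstructed $4$-dimensional surgery problem with no topological solution, whose kernel is represented by three mutually disjoint transverse pairs of immersed spheres, and each pair has cyclic image in the fundamental group.
\end{thm}

The closest earlier work is the recent disproof of the disk embedding conjecture by OpenAI \cite{O1, O2}. It shows that the surgery and s-cobordism conjectures cannot both hold, without deciding between them. Its examples are built from gropes imposing a long list of independently conjugated commutator relations. We use no result of those papers, but we take their strategy from them. One cuts along $3$-manifolds with torus boundary, truncates the Koszul complexes of their representation spaces by $p$-th powers, obtains a non-zero pairing from transversality, and deforms the boundary holonomy to first order. The Chern--Simons potentials and their algebraization, central in \cite{O1, O2}, are replaced here by one application of Poincar\'e duality (lemma \ref{duality}). The other new ingredients are a linear dichotomy (lemma \ref{dichotomy}), a twisting that makes its two outcomes equally useful, and the propagation of first-order deformations along a large tree.

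Here is the idea. The zero surgery on $Wh(L)$ is made from the exterior of two parallel copies of $L$, glued so that each meridian is a longitude in the next block of the free cover. If no $L\cup l_i'$ is homotopically trivial, repeated substitution writes a meridian as a commutator of distant meridians, with no repeated letter. In a free slice complement this meridian bounds a disk in a finite union $X$ of fundamental domains. The distant meridians lie on unknown $3$-manifolds in $\partial X$, which may impose relations on them. The homotopy solution of \cite{FK} shows how effective such relations can be. We prove that they cannot kill this commutator.

The word ``freely'' matters. The proof uses that the slice complement has a free fundamental group carried by its boundary. This is the condition supplied by surgery, although the meridians are sometimes left out of the definition, as in \cite{CP}. We do not decide whether these doubles are slice with some other complement.

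The paper is organized as follows. Section \ref{Milnor} reduces the three theorems to a single proposition. Section \ref{cutting} constructs $X$ and computes holonomies in it. Section \ref{walls} studies one $3$-manifold with torus boundary. Section \ref{transfer} associates to $X$ an operator with non-zero trace, and section \ref{proof} derives the contradiction. Section \ref{questions} lists what is left open.

\section{The Milnor group and the $+$ condition}\label{Milnor}

The Milnor group $ML$ is the quotient of $\pi_1(S^3\smallsetminus L)$ in which each meridian commutes with its conjugates. We use three facts from \cite{M}. If $L$ is homotopically trivial, meridians $g_1,\ldots,g_n$ identify $ML$ with the free Milnor group $MF_n$. For such $L$, a link $L\cup\gamma$ is homotopically trivial if and only if $\gamma=1$ in $ML$. Finally, the Magnus expansion $g_i\mapsto 1+x_i$ embeds $MF_n$ in the ring of non-commutative integral polynomials modulo monomials with a repeated variable.

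From now on $L$ is homotopically trivial. Let $1+P_i$ be the expansion of the untwisted longitude $\lambda_i$, written without repeated variables. Then
\begin{equation}\label{plus}
P_i=0\quad\Longleftrightarrow\quad L\cup l_i'\ \text{is homotopically trivial.}
\end{equation}
Setting $x_i=0$ in $1+P_i$ gives the class of $l_i$ in $M(L\smallsetminus l_i)$, which is trivial. The coefficient of $x_i$ is the framing. Therefore \emph{every monomial of $P_i$ contains $x_i$ and at least one other variable.}

Let $\mathcal S_0$ denote zero-framed surgery. Sections \ref{cutting}--\ref{proof} prove the following.

\begin{proposition}\label{main}
Suppose $P_i\ne0$ for all $i$. Then $\mathcal S_0(Wh(L))$ does not bound a compact oriented topological $4$-manifold $W$ such that $H_2(W)=0$, the group $\pi_1W$ is free of rank $n$, and $\pi_1\partial W\to\pi_1W$ is onto.
\end{proposition}

\begin{proof}[Proof of theorem \ref{general}]
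The exterior of free slice disks is such a manifold $W$. So some $P_i$ vanishes; renumber so that $i=n$, and use (\ref{plus}). Forgetting the last disk kills one free generator, so $Wh(L\smallsetminus l_n)$ is freely slice. Continue by induction.
\end{proof}

\begin{proof}[Proof of theorem \ref{three}]
All $\bar\mu$-invariants of $L$ of length at most three vanish, so those of length four are integers. The coefficient of $x_2x_3x_1$ in $P_1$ is $\bar\mu_{2311}=\bar\mu_{1123}$ \cite{M2}, and similarly for $P_2,P_3$. Proposition \ref{main} applies.

For an example, let $Wh_{\rm ram}$ be the Whitehead link together with a parallel copy of one component. Give the other component the label $i$. By the formula for parallel copies \cite{M2}, the invariants of length at most three vanish, $\bar\mu_{iijk}=\pm1$, and the two other invariants in the theorem are zero. Take a band sum of three such links, with $i=1,2,3$. The first non-vanishing invariants add \cite{Co, Kr}, so the result is homotopically trivial and all three invariants are $\pm1$.
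\end{proof}

\begin{proof}[Proof of theorem \ref{surgery}]
Take $L$ as in theorem \ref{three}. Let $M$ be $D^4$ with a plumbed pair of zero-framed $2$-handles attached along each $l_i\cup l_i'$. Then $\partial M=\mathcal S_0(Wh(L))$, and $M$ is the source of an unobstructed surgery problem with target $\natural^3S^1\times D^3$ \cite[Section 5.1]{FK}. A solution would contradict proposition \ref{main}.

Choose disjoint framed immersed disks in $D^4$ for the $l_i$, and parallel disks for the $l_i'$. Together with the handle cores they form three disjoint pairs of spheres representing the kernel. The image of the $i$-th pair in $\pi_1M$ is generated by the $i$-th plumbing loop.
\end{proof}

\section{Cutting a free slice complement}\label{cutting}

Assume that all $P_i\neq0$ and that $W$ exists.

\subsection{Walls}
Let $C$ be the exterior of $L\cup L'$, where $L'=(l_1',\ldots,l_n')$. The plumbing description \cite[Lemma 5.1]{FK} presents $\partial W$ as $C$ with the tori of $l_i$ and $l_i'$ identified to one torus $T_i$, exchanging meridians and longitudes. Let $\alpha_i,\beta_i\subset T_i$ be the meridians of $l_i$ and $l_i'$. Up to orientation, $\beta_i$ is the longitude of $l_i$ and $\alpha_i$ is the longitude of $l_i'$. The tori define a map $\partial W\to\bigvee^nS^1$. Write $F=\langle t_1,\ldots,t_n\rangle$ for the fundamental group of the wedge.

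\begin{lemma}\label{cuts}
This map extends to a homotopy equivalence $W\to\bigvee^nS^1$ for which the preimage of the midpoint of the $i$-th circle is a connected bicollared $3$-manifold $Y_i$ with $\partial Y_i=T_i$.
\end{lemma}

\begin{proof}
The kernel of $\pi_1\partial W\to F$ is normally generated by the $\alpha_i,\beta_i$. These are also longitudes, so they lie in the commutator subgroup of $\pi_1C$. The kernel is therefore perfect, and it dies in the free group $\pi_1W$. The induced surjection $F\to\pi_1W$ is an isomorphism since the ranks agree. So the map extends.

The pair $(W,\partial W)$ is $1$-connected. Duality gives $H_3(\widetilde W)=H_4(\widetilde W)=0$ and $H_2(\widetilde W)\cong\Hom(H_2(W,\partial W;\Z F),\Z F)$. This module is the kernel of a map of free modules. It is projective because $\Z F$ has global dimension two, and hence free \cite{Ba}. Its coinvariants are $H_2(W)=0$, so it is zero. Thus the extension is a homotopy equivalence.

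Make the map transverse to the midpoints \cite[Chapter 9]{FQ} and discard closed components of the preimages. The remaining hypersurfaces define a map which is unchanged on $\partial W$, and so is unchanged on $\pi_1W$.
\end{proof}

We call the $Y_i$ \emph{walls}. Cutting along them leaves a connected manifold $V\supset C$. The cover $\widetilde W$ is a union of copies $V_v\supset C_v$, $v\in F$. The torus of $l_i$ in $C_v$ is glued to the torus of $l_i'$ in $C_{vt_i}$.

A tube around $l_i$, with $l_i\cup l_i'$ removed, is a pair of pants times a circle. Choose base paths in $C$ through these pairs of pants. Then the meridian of the tube is $g_i=\alpha_i\beta_i$, and both components have the based longitude $\lambda_i$. The copies of these paths form a tree in $\widetilde W$, which we use to base the copies $g_i(v),\lambda_i(v)$ of these curves.

\subsection{A large tree}\label{tree}
Since $\widetilde W$ is simply connected, there is $r\ge1$ such that $g_1(1)$ is null-homotopic in the union of the $V_v$ with $|v|\le r$.

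For each $i$ fix a shortest monomial $w_i$ of $P_i$, with coefficient $\mu_i\ne0$. Let $J_i$ be the set of indices other than $i$ occurring in $w_i$, and put $n_i=|J_i|\ge1$.

A \emph{segment of type $(i,d)$} centered at $v$ is the set $\{vt_i^s:|s|\le d\}$. We call $i$ its color. Start with the segments of types $(i,r)$, $1\le i\le n$, centered at $1$. Given a segment of type $(i,d)$, a vertex on it at distance $s\ge1$ from the center, and a color $j\ne i$, add a segment of type $(j,d')$ centered at that vertex. Here
\begin{equation}\label{depth}
d'=1\ \text{ if } s=d \text{ and } n_j<n_i,\qquad d'=d-s\ \text{ otherwise.}
\end{equation}
The pair $(d,n_i)$ decreases lexicographically, so the process stops. The union $\Sigma$ of the segments is a finite subtree of the Cayley tree containing the ball of radius $r$. Each of its vertices lies on exactly one segment of each color.

Set $X=\bigcup_{v\in\Sigma}V_v$. Then
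\begin{equation}\label{dies}
g_1(1)=1\in\pi_1X .
\end{equation}
A segment $\ell$ of color $i$ has a forward and a backward end. At these ends $\partial X$ contains copies $Y_\ell^+$, $Y_\ell^-$ of $Y_\ell:=Y_i$. Call $\alpha_\ell^+\subset Y_\ell^+$ and $\beta_\ell^-\subset Y_\ell^-$ the \emph{inputs}. They are meridians in the adjacent copies of $C$. The \emph{outputs} $\beta_\ell^+$, $\alpha_\ell^-$ are longitudes there.

Gluing each $Y_\ell^+$ to $Y_\ell^-$ gives a finite cover $\widehat W$ of $W$. It is homotopy equivalent to a graph in which $X$ maps to a tree. Let $U$ be a vector space over a field $k$, and choose automorphisms $\tau_\ell$ of $U$. They define a local system on $\widehat W$ which is trivial on $X$. Its homology vanishes above degree one, and $H_1(X;U)\to H_1(\widehat W;U)$ is zero. By Mayer--Vietoris,
\begin{equation}\label{MV}
\sum_\ell\,(i_\ell^+\otimes1-i_\ell^-\otimes\tau_\ell)\co\ \bigoplus_\ell H_j(Y_\ell;k)\otimes U\ \xrightarrow{\ \cong\ }\ H_j(X;k)\otimes U\qquad(j\ge1),
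\end{equation}
where $i^\pm_\ell$ are the inclusions.

\subsection{Active segments}\label{active}
Let $\e$ be a function assigning a sign to each segment. It selects the forward or the backward half. Declare the segment $\ell_0$ of color $1$ through $1$ to be \emph{active}. If $\ell$ is active of color $i$, and $v$ is a non-central vertex on its selected half, declare the segments through $v$ with colors in $J_i$ to be active.

The \emph{address} of an active segment is the list of pairs (distance from the center, new color) leading to it from $\ell_0$. The two halves of a segment are symmetric. So the set of addresses does not depend on $\e$, and for every $\e$ each address belongs to exactly one active segment. Let $q$ be the number of addresses.

We order the addresses using a word in letters $u_\ell$. For an active $\ell$ of type $(i,d)$ put $\omega_{d+1}=u_\ell$. For $s=d,\ldots,1$ obtain $\omega_s$ from $w_i$ as follows: replace $x_i$ by $\omega_{s+1}$, and replace each other $x_j$ by $\omega(\ell')$, where $\ell'$ is the active segment of color $j$ meeting $\ell$ at distance $s$. Put $\omega(\ell)=\omega_1$. The word $\omega(\ell_0)$ contains each address once, in an order independent of $\e$. Let $s(\ell)\in\{1,\ldots,q\}$ be the position of the address of $\ell$. For segments that are never active put $s(\ell)=1$.

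\subsection{First-order holonomy}\label{holonomy}
Choose an odd prime $p$ dividing no $\mu_i$, and let $k=\mathbb F_p$. Let $\g$ be the algebra of $(q+1)\times(q+1)$ matrices over $k$, with the form $\langle u,u'\rangle={\rm tr}(uu')$ and dual bases $e_j,e^j$. Let $\tau_\ell$ be conjugation by the permutation matrix of the transposition $(s(\ell),s(\ell)+1)$.

For each segment take two matrices $a_\ell,b_\ell$ of commuting variables. Let $R_\ell$ be the polynomial ring in their entries modulo all quadratic monomials, and put $R=\bigotimes_\ell R_\ell$. The entries of $a_\ell,b_\ell$ generate an ideal $I_\ell\subset R$ with $I_\ell^2=0$. All rings below are finite-dimensional local $k$-algebras, and $\m$ denotes the maximal ideal.

A \emph{marked representation} over an $R$-algebra is a homomorphism $\rho\co\pi_1X\to1+\g\otimes\m$ such that
\[
\rho(\alpha_\ell^+)=1+a_\ell,\qquad\rho(\beta_\ell^-)=1+\tau_\ell b_\ell .
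\]
Consider the following equations for $x_i(v),y_i(v)\in\g\otimes\m$, $v\in\Sigma$:
\begin{equation}\label{system}
y_i(v)=P_i(x_1(v),\ldots,x_n(v)),\qquad x_i(v)=\pm y_i(vt_i)\pm y_i(vt_i^{-1}).
\end{equation}
The signs are those of the gluing. At the forward end of a segment $\ell$ the term $\pm y_i(vt_i)$ is replaced by $a_\ell$. At the backward end $\pm y_i(vt_i^{-1})$ is replaced by $\tau_\ell b_\ell$.

The $P_i$ have no constant or linear terms, so iteration gives a unique solution over any $R$-algebra. It is the image of the solution over $R$. Since each monomial of $P_i$ contains $x_i$, the entries of $x_i(v)$ lie in $I_\ell$ and those of $y_i(v)$ lie in $I_\ell\m$, where $\ell$ is the segment of color $i$ through $v$.

\begin{lemma}\label{onshell}
Every marked representation has $\rho(g_i(v))=1+x_i(v)$ and $\rho(\lambda_i(v))=1+y_i(v)$.
\end{lemma}

\begin{proof}
Suppose this holds modulo $\m^s$; the case $s=1$ is trivial. Work modulo $\m^{s+1}$. The holonomies of all meridians and longitudes along $\ell$ are congruent to $1$ modulo the ideal $I_\ell+\m^s$, whose square is zero. So $\rho(g_i(v))$ commutes with its conjugates. On the exterior of $L$ inside $C_v$, the representation therefore factors through $ML$, and it is computed by the Magnus expansion. This gives the first equation in (\ref{system}). The relation $g_i=\alpha_i\beta_i$ and the gluing give the second. The solution is unique.
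\end{proof}

In particular there are matrices $a'_\ell,b'_\ell$ with entries in $I_\ell\m\subset R$ such that every marked representation has
\begin{equation}\label{outputs}
\rho(\beta_\ell^+)=1+b'_\ell,\qquad\rho(\alpha_\ell^-)=1+\tau_\ell a'_\ell .
\end{equation}

Given $\e$, let $R_\e$ be the quotient of $R$ by the ideals of the inactive segments. For an active $\ell$ put $u_\ell=a_\ell$ if $\e(\ell)=+$ and $u_\ell=\tau_\ell b_\ell$ if $\e(\ell)=-$. If $\ell$ is a single vertex, put $u_\ell=a_\ell+\tau_\ell b_\ell$ instead.

\begin{lemma}\label{propagation}
The following hold over $R_\e$.
\begin{enumerate}
\item[(a)] $x_1(1)$ is a multilinear non-commutative polynomial in the $q$ matrices $u_\ell$. The coefficient of $\omega(\ell_0)$ in it is non-zero in $k$.
\item[(b)] For each active $\ell$ there is a segment $\ell'\neq\ell$ such that the entries of $a'_\ell$ lie in $I_\ell I_{\ell'}$.
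\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ be active of type $(i,d)$, $d\ge1$. Let $v_0$ be its center and $v_1,\ldots,v_d$ its selected half. At non-central vertices of the other half $y_i=0$, since no other color is active there. At $v_s$, $s\geq 1$, the active colors are $J_i\cup\{i\}$. As $w_i$ is shortest, only monomials using all of these colors survive. So $y_i(v_s)=\Lambda_sx_i(v_s)$, where the linear operator $\Lambda_s$ has entries in $I_{\ell_s}$ for some other segment $\ell_s$ through $v_s$.

We have $x_i(v_0)=\pm y_i(v_1)$, so the entries of $y_i(v_0)$ lie in $I_{\ell_1}$. Suppose the entries of $y_i(v_{s-1})$ lie in $I_{\ell_s}$. Then $\Lambda_sy_i(v_{s-1})=0$. For $s<d$ this gives $y_i(v_s)=\pm\Lambda_sy_i(v_{s+1})$, with entries in $I_{\ell_{s+1}}$. For $s=d$ it gives $y_i(v_d)=\Lambda_du_\ell$. Hence
\[
x_i(v_0)=\pm\Lambda_1\cdots\Lambda_d\,u_\ell .
\]
If $d=0$, then $x_i(v_0)=u_\ell$.

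The operators $\Lambda_s$ are built from the central values of the side segments, to which the same formula applies. At each step, polynomials in disjoint sets of letters are substituted in a multilinear polynomial. So distinct monomials stay distinct, and the coefficient of $\omega(\ell_0)$ is, up to sign, a product of numbers $\mu_i$. This proves (a).

If $d\ge1$, the value of $y_i$ at the backward end is $0$ or $\Lambda_dx_i(v_d)$, which proves (b). Suppose $\ell$ is a single vertex of color $j$, lying on an active segment $\ell'$ of color $i$. By (\ref{depth}), $n_j\ge n_i$. Every monomial of $P_j$ has at least $n_j+1$ letters, while only $n_i+1$ colors are active at this vertex. So each surviving monomial contains both $x_j$ and $x_i$.
\end{proof}

\section{The Koszul algebra of a wall}\label{walls}

\subsection{Koszul algebras}
Consider a finite $2$-complex with one vertex. Suppose some of its generators have prescribed values in $1+\g\otimes\m_R$. Give each remaining generator $c$ the value $1+z_c$, where $z_c$ is a matrix of variables. Let $S$ be the polynomial ring in these variables modulo their $p$-th powers. For each relation $r$ take a matrix $\theta_r$ of odd variables of degree one. The \emph{Koszul algebra} is
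\[
K=R\otimes S\otimes\Lambda[\theta],\qquad d\theta_r=r-1 ,
\]
where the word $r$ is evaluated on the given matrices. The ring $H_0(K)$ carries a representation of the fundamental group with the prescribed values. The linear part of $d$ is the cellular boundary tensored with $\g^*$.

Every element of the maximal ideal of $R\otimes S$ has $p$-th power zero. The coefficient of the top monomial $\prod z^{p-1}\prod\theta$ is a functional $\int\co K\to R$ with $\int d=0$, and the pairing $\int uv$ is perfect.

\subsection{Duality}
Let $Y$ be a wall, with $\alpha,\beta\subset T=\partial Y$. Choose a one-vertex $2$-complex homotopy equivalent to $Y$ that contains $\alpha\vee\beta$. Suppose $a,b$ are matrices with entries in a single square-zero ideal of $R$. Let $K_Y(a,b)$ be the Koszul algebra with $\alpha=1+a$ and $\beta=1+b$. Its differential is
\[
d=d_0+A(a)+B(b).
\]
For $u\in\g$, the operator $A(u)$ is the $S$-linear odd derivation taking $\theta_r$ to $\partial_{\alpha,u}r$, the derivative of $r$ in the variable $\alpha$ in the direction $u$, at $\alpha=\beta=1$. The operator $B(u)$ is defined in the same way from $\beta$.

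All these operators anticommute with each other and with $d_0$. So $A(u),B(u)$ act, with degree $-1$, on the finite-dimensional graded vector space
\[
E=H_*(S\otimes\Lambda[\theta],d_0).
\]

Choose a contraction $\iota,\pi,h$ of this complex onto $E$, with $\pi\iota=1$ and $1-\iota\pi=d_0h+hd_0$. Put $d_1=A(a)+B(b)$. Any product with two factors $d_1$ vanishes, so
\begin{equation}\label{perturb}
\iota-hd_1\iota\quad\text{and}\quad\pi-\pi d_1h
\end{equation}
are chain maps between $K_Y(a,b)$ and $(R\otimes E,\,A(a)+B(b))$.

The next lemma is the point at which it matters that $Y$ is a $3$-manifold.

\begin{lemma}\label{duality}
$\sum_jA(e^j)B(e_j)=0$ on $E$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the free $S$-module of $S$-linear derivations of degree $-1$ of $S\otimes\Lambda[\theta]$. The module $\Lambda_S^2\mathcal D$ acts by composition. We must show that $\Omega=\sum_jA(e^j)\wedge B(e_j)$ acts by zero on homology.

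Let $\mathfrak r\subset S$ be the ideal generated by the entries of the matrices $r-1$. Let $\mathcal D'\subset\mathcal D$ be spanned by the commutators $[\partial/\partial z,d_0]$, where $z$ runs over the variables. These are defined because $\partial(z^p)/\partial z=0$. Multiplication by an element of $\mathfrak r$ is null-homotopic, and so is each of these commutators. Hence $\mathfrak r\Lambda^2\mathcal D+\mathcal D'\wedge\mathcal D$ acts by zero on $E$. It suffices to prove that $\Omega$ vanishes in $\Lambda^2Q$, where $Q=\mathcal D/(\mathfrak r\mathcal D+\mathcal D')$.

The ring $O=S/\mathfrak r$ carries a representation of $\pi_1Y$ which is trivial on $T$. Conjugation makes $\g\otimes O$ a local system, self-dual under the trace form. By Fox calculus, the derivative of the relations is its cellular coboundary. Therefore
\[
Q=H^2(Y,\alpha\vee\beta;\g\otimes O),\qquad A(u)=\delta(\alpha^*\otimes u),\qquad B(u)=\delta(\beta^*\otimes u),
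\]
where $\delta$ is the connecting map of the pair. The pair is $2$-dimensional, so
\[
H^2(Y,\alpha\vee\beta;\g\otimes Q)=Q\otimes_OQ,\qquad H_2(Y,\alpha\vee\beta;\g\otimes Q)=\Hom_O(Q,Q).
\]
The boundary of the class corresponding to the identity of $Q$ is
\[
\sum_j\big(\alpha\otimes e_j\otimes A(e^j)+\beta\otimes e_j\otimes B(e^j)\big)\in H_1(T;\g\otimes Q).
\]
This class dies in $Y$. By Poincar\'e--Lefschetz duality, its dual
\[
\pm\sum_j\big(\beta^*\otimes e_j\otimes A(e^j)-\alpha^*\otimes e_j\otimes B(e^j)\big)\in H^1(T;\g\otimes Q)
\]
extends over $Y$. So it is killed by $\delta$:
\[
\sum_j\big(B(e_j)\otimes A(e^j)-A(e_j)\otimes B(e^j)\big)=0\in Q\otimes_OQ .
\]
Thus $2\Omega=0$ in $\Lambda^2Q$, and $p$ is odd.
\end{proof}

\subsection{A dichotomy}
The kernel of $H_1(T;k)\to H_1(Y;k)$ has dimension one, so at least one of $\alpha$, $\beta$ survives in $Y$. Lemma \ref{dichotomy} plays the same role for $E$. Set
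\[
Z=\bigcap_u\ker B(u),\qquad Z'=\sum_uA(u)Z\subset Z,\qquad\overline E=Z/Z'.
\]
Let $\mathcal H$ be the space of degree zero endomorphisms of $E$ which take values in $Z$ and vanish on $Z'$. Each $h\in\mathcal H$ induces an endomorphism $\bar h$ of $\overline E$, and every degree zero endomorphism of $\overline E$ arises in this way.

\begin{lemma}\label{dichotomy}
Let $\n\subset\g$ be a subspace and $f\in\g\smallsetminus\n$. There are degree zero projections $\pi^\pm$ of $\overline E$ with $\pi^++\pi^-=1$, and elements $\sigma^\pm=\sum_je_j\otimes h_j^\pm\in\g\otimes\mathcal H$, such that
\begin{align}
&\sum_jA(e_j)h_j^+=0,&&\bar\sigma^+\in f\otimes\pi^++\n\otimes\End\overline E,\label{typeplus}\\
&\sum_jh_j^-B(e_j)=0,&&\bar\sigma^-\in\n^\perp\otimes\End\overline E,\quad\langle f,\bar\sigma^-\rangle=\pi^-.\label{typeminus}
\end{align}
\end{lemma}

\begin{proof}
All choices below are homogeneous. Consider
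\[
E\xrightarrow{\ \mathcal B\ }\g\otimes E\xrightarrow{\ \mathcal A\ }E,\qquad\mathcal Bv=\sum_je^j\otimes B(e_j)v,\qquad\mathcal A(u\otimes v)=A(u)v .
\]
Lemma \ref{duality} says that $\mathcal A\mathcal B=0$. Let $\mathcal K=\mathcal B(E)\cap(\g\otimes Z)$, with image $\overline{\mathcal K}$ in $\g\otimes\overline E$. Put
\[
\Pi=\{v\in\overline E:\ f\otimes v\in\overline{\mathcal K}+\n\otimes\overline E\}.
\]
Extend a basis of $\Pi$ to a basis $\{v_\nu\}$ of $\overline E$, with dual basis $\{\chi_\nu\}$. Let $\pi^+$ be the projection onto $\Pi$ along the other basis vectors. Lift each $v_\nu$ to $Z$. Regard $\chi_\nu$ as a functional on $Z$ and extend it to $E$.

For $v_\nu\in\Pi$ choose $\kappa_\nu\in\mathcal K$ whose image lies in $f\otimes v_\nu+\n\otimes\overline E$. The sum $\sigma^+=\sum\kappa_\nu\otimes\chi_\nu$ satisfies (\ref{typeplus}).

For $v_\nu\notin\Pi$ the functional $\chi_\nu$ vanishes on $\Pi$. So there is a functional on $\g\otimes\overline E$ which vanishes on $\overline{\mathcal K}+\n\otimes\overline E$ and sends $f\otimes v$ to $\chi_\nu(v)$. Its pullback to $\g\otimes Z$ vanishes on $\mathcal K$. It therefore extends to a functional $\Xi_\nu$ on $\g\otimes E$ with $\Xi_\nu\mathcal B=0$. The maps
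\[
h_j^-(v)=\sum_{v_\nu\notin\Pi}\Xi_\nu(e^j\otimes v)\,v_\nu
\]
satisfy (\ref{typeminus}).
\end{proof}

\section{The transfer operator}\label{transfer}

Let $E_\ell,A_\ell,B_\ell$ be the data of the wall $Y_\ell$, and put $\mathbf E=\bigotimes_\ell E_\ell$, with the usual sign rule. The two families of walls in $\partial X$ give two differentials on $R\otimes\mathbf E$:
\[
d^+=\sum_\ell\big(A_\ell(a_\ell)+B_\ell(b'_\ell)\big),\qquad d^-=\sum_\ell\big(A_\ell(a'_\ell)+B_\ell(b_\ell)\big).
\]
We write $\str$ for the supertrace.

\begin{proposition}\label{operator}
There is an $R$-linear endomorphism $\Phi$ of $R\otimes\mathbf E$, of degree zero, with the following properties.
\begin{enumerate}
\item[(i)] $\Phi d^+=d^-\Phi$.
\item[(ii)] Its reduction $\Phi_0$ modulo $\m$ has $\str\Phi_0\ne0$.
\item[(iii)] For each entry $w\in R$ of $x_1(1)$ there is an $R$-linear map $H$ of degree one with $w\Phi=Hd^++d^-H$.
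\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to construct a map with these properties from
\[
K^+=\bigotimes_\ell K_{Y_\ell}(a_\ell,b'_\ell)\quad\text{to}\quad K^-=\bigotimes_\ell K_{Y_\ell}(a'_\ell,b_\ell),
\]
where the tensor products are over $R$. Composing with the maps (\ref{perturb}) then gives $\Phi$, since a chain map and the map it induces on homology have the same supertrace.

Replace $X$ by a finite CW complex with one vertex that contains the wedge of the chosen complexes for all $Y_\ell^\pm$. Let $K_X$ be the Koszul algebra of its $2$-skeleton, with the inputs prescribed as in section \ref{holonomy} and all other generators variable. Let $S_X$ be its truncated polynomial ring. Then $H_0(K_X)$ carries a marked representation.

\smallskip
\emph{Step 1: restriction to the walls.} We define maps of differential graded $R$-algebras $\varphi^\pm\co K^\pm\to K_X$. Fix $\ell$ and omit it from the notation. A generator $c\ne\alpha,\beta$ of $Y$ has a copy $c^+$ in $Y^+$; put $\varphi^+(z_c)=z_{c^+}$. By (\ref{outputs}),
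\[
\beta^+-1-b'=d\eta^+
\]
for a matrix $\eta^+$ of degree one elements of $K_X$. For a relation $r$ of $Y$, each entry of
\[
r(1+a,1+b',c^+)-r(1+a,\beta^+,c^+)
\]
is a combination of the entries of $\beta^+-1-b'$ with coefficients in $R\otimes S_X$. Let $\varphi^+(\theta_r)$ be $\theta_{r^+}$ plus the same combinations of the entries of $\eta^+$. Then $\varphi^+$ commutes with $d$. Define $\varphi^-$ in the same way from $Y^-$, exchanging $\alpha$ and $\beta$ and applying $\tau^{-1}$ to all matrices of $K_X$.

\smallskip
\emph{Step 2: linear parts.} Put
\[
C^Y_*=\bigoplus_\ell C_*(Y_\ell,\alpha\vee\beta)\otimes\g^*,\qquad C^X_*=C_*(X,\text{inputs})\otimes\g^* .
\]
In degrees one and two these are the spans of the even and odd variables. Modulo $\m_R$, the linear part of $\varphi^+-\varphi^-$ is a chain map $\Delta\co C^Y_*\to C^X_*$. We claim that it is an injective quasi-isomorphism.

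Start with the map of absolute reduced chain complexes inducing (\ref{MV}), with $U=\g^*$. It is a quasi-isomorphism. The entries of $b'$ lie in $\m^2$, and the entries of the inputs are independent modulo $\m^2$. So the constant part of $\eta^+$ is a $2$-chain whose absolute boundary is the output $\beta^+$. The same holds for $\eta^-$ and $\alpha^-$.

Use these chains as a chain homotopy which removes the outputs. On a $2$-cell $r$, this subtracts the chain for $\beta^+$ times the exponent sum of $\beta$ in $r$, and similarly on the other side. These are exactly the constant parts of the corrections in step 1. The new chain map sends $\alpha$ to $\alpha^+$ and $\beta$ to $-\beta^-$, the latter with the twist $\tau$. So it takes the span of all $\alpha,\beta$ isomorphically to the span of the inputs. The induced map of quotients is $\Delta$, which is therefore a quasi-isomorphism.

The map $\Delta$ is injective in degree one because the generators $c^+$ are distinct. An element of its kernel in degree two is then a cycle, so it is zero. This proves the claim.

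\smallskip
\emph{Step 3: a cycle in $K_X$.} The cokernel of $\Delta$ is acyclic. Choose $\vartheta_1,\ldots,\vartheta_m\in C_2^X$ whose boundaries form a basis of the cokernel in degree one. Their images extend to a basis of the cokernel in degree two by boundaries of elements of $C_3^X$.

Each of these boundaries is the constant part of a degree one cycle $\zeta_j\in K_X$. Indeed, a $3$-cell gives an identity $\prod_jU_jr_j^{\pm1}U_j^{-1}=1$ in the free group, with $\sum\pm r_j$ its cellular boundary. Evaluate on matrices and use
\[
\prod_jG_j-1=\sum_jG_1\cdots G_{j-1}(G_j-1),\qquad r^{-1}-1=-r^{-1}(r-1).
\]
Replacing each $r_j-1$ by $\theta_{r_j}$ gives a matrix of cycles with constant part $\sum\pm\theta_{r_j}$. Now set
\[
\xi=\prod_j\vartheta_j(d\vartheta_j)^{p-1}\cdot\prod_j\zeta_j .
\]
This is a cycle, since $(d\vartheta_j)^p=0$.

\smallskip
\emph{Step 4: the operator.} Define $\Phi\co K^+\to K^-$ by
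\[
\int\Phi(u)\,v=\int\xi\,\varphi^+(u)\,\varphi^-(v).
\]
It has degree zero because $\deg\xi=\dim C_2^X-\dim C_2^Y$. The identity $\int d=0$ and the Leibniz rule give (i).

By (\ref{dies}) and lemma \ref{onshell}, each entry $w$ of $x_1(1)$ vanishes in $H_0(K_X)$. Write $w=d\eta$. Replacing $\xi$ by $\xi\eta$ in the definition of $\Phi$ gives a map $H$, and the same calculation gives (iii).

For (ii), work modulo $\m_R$. We have $(z-z')^{p-1}=\sum_iz^i(z')^{p-1-i}$. So the sum of tensor products of dual bases for $\int$, taken with the signs of the supertrace, is
\[
\pm\prod(z\otimes1-1\otimes z)^{p-1}\prod(\theta\otimes1-1\otimes\theta).
\]
The products are over all variables of the walls. Therefore
\[
\str\Phi_0=\pm\int\xi\prod(\varphi^+z-\varphi^-z)^{p-1}\prod(\varphi^+\theta-\varphi^-\theta).
\]
By steps 2 and 3, the elements $\varphi^+z-\varphi^-z$ and $d\vartheta_j$ form a basis of $\m/\m^2$ for $S_X$. Their $p$-th powers vanish, so they give another presentation of $S_X$ as a truncated polynomial ring. The product of their $(p-1)$-st powers is thus a non-zero multiple of the top even monomial. It annihilates $\m$, so only the constant parts of the odd factors contribute. These form a basis of $C^X_2$. Hence the integral is non-zero.
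\end{proof}

\section{Proof of proposition \ref{main}}\label{proof}

We construct a cycle which pairs non-trivially with the null-homotopic map $w\Phi$.

\subsection{Choosing the ends}
The entries of $a'_\ell,b'_\ell$ lie in $\m^2$. The linear terms of (i) therefore give
\[
\Phi_0A_\ell(u)=0,\qquad B_\ell(u)\Phi_0=0\qquad\text{for all }\ell,u .
\]
So $\Phi_0$ takes values in $\bigotimes Z_\ell$ and kills any tensor with a factor in some $Z'_\ell$. It induces an endomorphism $\overline\Phi_0$ of $\bigotimes\overline E_\ell$ with the same supertrace. Moreover
\begin{equation}\label{bar}
\str\Big(\Phi_0\bigotimes h_\ell\Big)=\str\Big(\overline\Phi_0\bigotimes\bar h_\ell\Big)\qquad\text{for }h_\ell\in\mathcal H_\ell .
\end{equation}

Let $f_s$ be the elementary matrix with entry $1$ in position $(s,s+1)$. Let $\p_s$ be spanned by $f_s$ and the lower triangular matrices, including the diagonal. Then $\n_s=\p_s^\perp$ consists of the strictly lower triangular matrices with zero $(s+1,s)$ entry.

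Apply lemma \ref{dichotomy} to the wall $Y_\ell$ with $f=f_s$ and $\n=\n_s$, where $s=s(\ell)$. The element $\bar\sigma_\ell^+$ lies in $\p_s\otimes\End\overline E_\ell$ and has $(s,s+1)$ entry $\pi_\ell^+$. The element $\bar\sigma_\ell^-$ lies in the same space and has $(s+1,s)$ entry $\pi_\ell^-$. The twist $\tau_\ell$ preserves $\p_s$ and exchanges these two entries. Therefore
\begin{equation}\label{both}
\bar\sigma_\ell^+,\ \tau_\ell\bar\sigma_\ell^-\in\p_s\otimes\End\overline E_\ell\quad\text{have $(s,s+1)$ entries}\quad\pi_\ell^+,\ \pi_\ell^- .
\end{equation}
This is the purpose of the twist: both ends of a segment now supply the same matrix entry.

Expand $1=\bigotimes(\pi_\ell^++\pi_\ell^-)$ and use (ii). There is a choice of signs $\e$ such that
\begin{equation}\label{nonzero}
\str\Big(\overline\Phi_0\bigotimes_\ell\pi_\ell^{\e(\ell)}\Big)\ne0 .
\end{equation}
Fix this $\e$, and pass from $R$ to its quotient $R_\e$. The terms of $d^\pm$ belonging to inactive segments become zero.

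\subsection{A cycle for one segment}
The dual $R_\ell^*$ of $R_\ell$ is $k\oplus\g\oplus\g$. The summand $k$ is spanned by the augmentation. The pair $(u,u')$ is the functional with $1\mapsto0$, $a_\ell\mapsto u$, $b_\ell\mapsto u'$.

Let $\ell$ be active, and write $R_\e=R_\ell\otimes R^\ell$. The matrices $a'_\ell,b'_\ell$ are linear in $a_\ell,b_\ell$ with coefficients in $R^\ell$. Denote their values on $(u,u')$ by $a'(u,u'),b'(u,u')\in\g\otimes R^\ell$. Omitting the subscript $\ell$, define an $R^\ell$-linear map by
\[
D\big((u,u')\otimes h\big)=\big(A(u)+B(b'(u,u'))\big)h-h\big(A(a'(u,u'))+B(u')\big),
\]
for degree zero $h\in\End E$. Put $\sigma_\ell=(\sigma^+,0)$ if $\e(\ell)=+$, and $\sigma_\ell=(0,\sigma^-)$ if $\e(\ell)=-$.

\begin{lemma}\label{cycle}
There is $\tilde\sigma_\ell\in R^\ell\otimes(\g\oplus\g)\otimes\End E$, congruent to $\sigma_\ell$ modulo the maximal ideal of $R^\ell$, with $D\tilde\sigma_\ell=0$.
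\end{lemma}

\begin{proof}
By lemma \ref{propagation}(b), all $a'(u,u')$ have entries in an ideal $I\subset R^\ell$ with $I^2=0$.

In $D\sigma_\ell$ the terms $B(\cdot)h$ vanish, since elements of $\mathcal H$ take values in $Z$. The terms $A(u)h$ and $hB(u')$ sum to zero by (\ref{typeplus}) or (\ref{typeminus}). What remains is a combination, with coefficients in $I$, of maps $hA(u)$ with $h\in\mathcal H$.

Such a map takes values in $Z$. It vanishes on $Z=\ker\mathcal B$, because $h$ vanishes on $Z'$. So it factors through $\mathcal B$, and has the form $\sum_jh'_jB(e_j)$ with $h'_j\co E\to Z$ of degree zero. Hence
\[
D\sigma_\ell=\sum_jh''_jB(e_j),\qquad h''_j\in I\otimes\Hom(E,Z).
\]
Put $\tilde\sigma_\ell=\sigma_\ell+\sum_j(0,e_j)\otimes h''_j$. Applying $D$ to the added sum gives three terms. The term $B(\cdot)h''_j$ is zero because $h''_j$ takes values in $Z$. The term containing $a'$ has coefficients in $I^2=0$. The last term is $-D\sigma_\ell$.
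\end{proof}

\subsection{The contradiction}
For an inactive $\ell$ choose $h_\ell\in\mathcal H_\ell$ with $\bar h_\ell=\pi_\ell^{\e(\ell)}$. Take the tensor product of these maps and of the $\tilde\sigma_\ell$ for active $\ell$. Let the coefficients of the $\tilde\sigma_\ell$ act on the $R_\e$-module $R_\e^*=\bigotimes_{\rm active}R_\ell^*$. The result is a degree zero element
\[
\sigma\in R_\e^*\otimes\End\mathbf E .
\]
Multiplication by elements of $R_\e$ commutes with $d^\pm$. So the summand of $d^+\sigma-\sigma d^-$ belonging to an active $\ell$ is obtained from $D\tilde\sigma_\ell=0$ by tensoring with the other factors and applying their coefficients. Thus $d^+\sigma=\sigma d^-$.

Let $w$ be the $(1,q+1)$ entry of $x_1(1)$. By (iii), and since $H$ and $d^\pm$ are odd,
\begin{equation}\label{zero}
\str(\Phi\,w\sigma)=\str\big((Hd^++d^-H)\sigma\big)=\str\big(H(d^+\sigma-\sigma d^-)\big)=0
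\end{equation}
in $R_\e^*$.

We now compute the left side directly. By lemma \ref{propagation}(a), $w$ is multilinear in the variables of all $q$ active segments. A correction term of some $\tilde\sigma_\ell$ has a coefficient in $\m$, and $w\m=0$ in $R_\e$. So the corrections do not contribute. Therefore $w\sigma$ is the augmentation tensored with the element of $\bigotimes\mathcal H_\ell$ obtained by substituting the $\sigma_\ell$ in $w$. By (\ref{bar}), we may compute the supertrace after passing to $\overline E_\ell$. There $u_\ell$ becomes $\bar\sigma_\ell^+$ or $\tau_\ell\bar\sigma_\ell^-$.

Consider a product of $q$ matrices, one from each of $\p_1,\ldots,\p_q$, in some order. A matrix in $\p_s$ can increase an index only from $s$ to $s+1$. So the $(1,q+1)$ entry of the product is zero unless the order is $1,\ldots,q$. In that case it is the product of the $(s,s+1)$ entries.

By the definition of $s(\ell)$, the monomial with this order is $\omega(\ell_0)$. Let $c\ne0$ be its coefficient, given by lemma \ref{propagation}(a). By (\ref{both}), the value of $\str(\Phi\,w\sigma)$ at $1\in R_\e$ is
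\[
c\cdot\str\Big(\overline\Phi_0\bigotimes_\ell\pi_\ell^{\e(\ell)}\Big).
\]
This is non-zero by (\ref{nonzero}), contradicting (\ref{zero}). Proposition \ref{main} follows, and with it theorems \ref{three}, \ref{general} and \ref{surgery}. \qed

\section{Remarks and questions}\label{questions}

\begin{remark}
The argument makes no assumption on the topology of the walls, and it does not bound their complexity. Their Poincar\'e duality is used only in lemma \ref{duality}. The hypothesis $P_i\ne0$ is needed for all $i$ because a side segment of any color may have to carry its deformation through many blocks. For a (homotopically trivial)$^+$ link the first equation in (\ref{system}) reads $y_i=0$, and nothing propagates, in agreement with \cite{FT}.
\end{remark}

Theorem \ref{general} and the theorem of \cite{FT} leave a range of links between them. It contains $Wh_{\rm ram}$, the example singled out in \cite{FK}, about which our obstruction says nothing.

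\begin{question}
Which links satisfying the conclusion of theorem \ref{general} have freely slice doubles? For three components, is it enough that $\bar\mu_{1123}\,\bar\mu_{2231}\,\bar\mu_{3312}=0$?
\end{question}

The null-homotopy (\ref{dies}) is essential to the proof. It may not exist when the group of the slice complement maps onto $F$ with a non-trivial perfect kernel.

\begin{question}
Is the Whitehead double of every homotopically trivial link topologically slice?
\end{question}

\begin{thebibliography}{CKP20}

\bibitem[Ba64]{Ba} H. Bass, \emph{Projective modules over free groups are free}, J. Algebra 1 (1964), 367--373.

\bibitem[CKP20]{CKP} J.C. Cha, M.H. Kim and M. Powell, \emph{A family of freely slice good boundary links}, Math. Ann. 376 (2020), 1009--1030.

\bibitem[CP16]{CP} J.C. Cha and M. Powell, \emph{Casson towers and slice links}, Invent. Math. 205 (2016), 413--457.

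\bibitem[Co90]{Co} T.D. Cochran, \emph{Derivatives of links: Milnor's concordance invariants and Massey's products}, Mem. Amer. Math. Soc. 84 (1990), no. 427.

\bibitem[CFT09]{CFT} T.D. Cochran, S. Friedl and P. Teichner, \emph{New constructions of slice links}, Comment. Math. Helv. 84 (2009), 617--638.

\bibitem[Fr88]{Fr88} M. Freedman, \emph{Whitehead$_3$ is a ``slice'' link}, Invent. Math. 94 (1988), 175--182.

\bibitem[FK16]{FK} M. Freedman and V. Krushkal, \emph{Engel relations in $4$-manifold topology}, Forum Math. Sigma 4 (2016), e22; arXiv:1412.5024.

\bibitem[FL89]{FL} M. Freedman and X.S. Lin, \emph{On the $(A,B)$-slice problem}, Topology 28 (1989), 91--110.

\bibitem[FQ90]{FQ} M. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton Math. Series 39, Princeton, NJ, 1990.

\bibitem[FT95]{FT} M. Freedman and P. Teichner, \emph{$4$-Manifold topology II: Dwyer's filtration and surgery kernels}, Invent. Math. 122 (1995), 531--557.

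\bibitem[Kr98]{Kr} V. Krushkal, \emph{Additivity properties of Milnor's $\bar\mu$-invariants}, J. Knot Theory Ramifications 7 (1998), 625--637.

\bibitem[Mil54]{M} J. Milnor, \emph{Link groups}, Ann. of Math. 59 (1954), 177--195.

\bibitem[Mil57]{M2} J. Milnor, \emph{Isotopy of links}, Algebraic geometry and topology, Princeton Univ. Press, 1957, 280--306.

\bibitem[Op26a]{O1} OpenAI, \emph{A boundary-only obstruction to four-dimensional disk embedding}, preprint, 24 September 2026, github.com/openai/math.

\bibitem[Op26b]{O2} OpenAI, \emph{A marked tensor obstruction to four-dimensional disk embedding}, preprint, 24 September 2026, github.com/openai/math.

\end{thebibliography}

\end{document}
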